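\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Prop]{Remark}
\newtheorem{Problem}[Prop]{\bf Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\dc}{\dim^{coa}_{rse}}
\newcommand{\DC}{\dim^{COA}_{RSE}}
\newcommand{\dls}{\dim^{large}_{scale}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Coarse dimensions without partitions of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Asymptotic dimension, coarse dimension, Lebesgue number, Higson corona}
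\subjclass[2020]{Primary: 54F45, 51F30, Secondary: 54D40, 05C48}

\begin{abstract}
Brodskiy and Dydak \cite{BD} attached five dimensions to an unbounded metric space and proved that each of them, when finite, equals the coarse dimension. This extends theorems of Dranishnikov \cite{Dr} and Dranishnikov--Keesling--Uspenskij \cite{DKU}. We give a short proof based on colorings and one pasting formula. It also shows that three of the five dimensions always coincide. A separate example shows that the finiteness hypothesis cannot be removed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One can define the dimension of a metric space $X$ at large scales by asking that certain families of sets have refinements of multiplicity at most $n+1$. Brodskiy and Dydak \cite{BD} do so in three ways.

1. Covers of very large Lebesgue number are refined by covers of large Lebesgue number. Arbitrary covers give Gromov's \cite{Gr} asymptotic dimension $\asdim(X)$, and finite covers give the minor asymptotic dimension $\ad(X)$.

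2. Families whose local Lebesgue number tends to infinity are refined by families of the same kind. Arbitrary families give the major coarse dimension $\DC(X)$, and finite families give the coarse dimension $\dc(X)$. For proper $X$ the latter is the covering dimension of the Higson corona.

3. Finite families of that kind are refined only on bounded sets far from a base point. This gives the large scale dimension $\dls(X)$.

The main theorem of \cite{BD} (see the introduction and 5.10, 6.2, 6.7--6.9 there) says that $\dls(X)=\dc(X)$ and that:
\begin{enumerate}
\item both $\DC(X)$ and $\ad(X)$ lie between $\dc(X)$ and $\asdim(X)$, the former being the lower bound;
\item for unbounded $X$, each of $\asdim(X)$, $\DC(X)$ and $\ad(X)$ is either infinite or equal to $\dc(X)$.
\end{enumerate}

For proper spaces, the inequality between the dimension of the corona and $\asdim(X)$ is due to Dranishnikov, Keesling and Uspenskij \cite{DKU}. The equality in the finite case is due to Dranishnikov \cite{Dr}, who used maps to polyhedra. The proof in \cite{BD} uses a tower of covers for $\DC(X)\le\asdim(X)$. For the equalities it uses canonical partitions of unity, an induction on multiplicity, and two arguments that paste refinements over the simplices of a nerve. Dydak and Mitra \cite{DM} later reproved the results of \cite{DKU} and \cite{Dr}. They pass from slowly oscillating maps into spheres to Lipschitz extensions, and from there, by barycentric maps, to covers.

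In this paper we prove the whole theorem with no partitions of unity, nerves, extensions of maps or induction on multiplicity. The argument gives a stronger statement (Theorem \ref{Main}): for every unbounded $X$,
$$\asdim(X)=\ad(X)=\DC(X)\ \ge\ \dc(X)=\dls(X),$$
with equality throughout if $\asdim(X)<\infty$.

Our strategy is to change a family independently on a sequence of bounded sets that lie far apart, which takes a single formula (Lemma \ref{Paste}). The upper bounds come from doing this on the even annuli about a point and then on the odd ones. The lower bounds come from doing it on finite sets that admit no good coloring. The proof occupies Sections 3--5 and uses no outside result except Tychonoff's theorem.

The ingredients have predecessors. Dydak and Mitra (\cite{DM}, Section 4) extend functions in two passes over annuli, and both \cite{BD} and \cite{DM} assemble a counterexample from pieces that tend to infinity. Uniting the sets of one color in order to get a finite cover is familiar from Isbell's comparison of the two uniform dimensions (\cite{Is}, Chapter V). The sources of the coloring lemmas are given in \ref{ColorCredit}. The simplification comes from running both directions through one operation on indexed families. That operation preserves the index set, so it treats finite and infinite families together.

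Section 6 is not part of the proof. It exhibits a proper space with $\asdim(X)=\infty$ and $\dc(X)=1$, so the one remaining inequality can be strict.

\section{Preliminaries}

We recall the definitions from \cite{BD}. For a nonempty bounded space, $\asdim$ and $\ad$ are $0$ and the other three dimensions are $-1$, so there is nothing to prove. From now on $X$ is an unbounded metric space with base point $x_0$, and $n\ge0$ is an integer.

Balls $B(x,r)$ are closed, and $B(A,r)=\bigcup_{x\in A}B(x,r)$. For bounded sets, $A\to\infty$ means $\dist(x_0,A)\to\infty$. An infimum over the empty set is $\infty$.

\begin{Def}
For a family $\cU=\{U_s\}_{s\in S}$ of subsets of $X$ and for $A\subset X$, the {\it Lebesgue number} is
$$L(\cU,A)=\inf_{x\in A}\ \sup_{s\in S}\ \dist(x,X\setminus U_s).$$
The family is {\it coarse} if $L(\cU,A)\to\infty$ as $A\to\infty$.
\end{Def}

A set that meets $A$ and has diameter less than $L(\cU,A)$ lies in an element of $\cU$. Thus $\cU$ is coarse if and only if, for every $M$, each set of diameter at most $M$ that is far enough from $x_0$ lies in an element of $\cU$.

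A family has {\it multiplicity} at most $n+1$ if no point lies in more than $n+1$ of its elements. A {\it refinement} of $\cU$ is a family each of whose elements lies in some $U_s$; it need not be a cover. A {\it shrinking} is a family $\{V_s\}_{s\in S}$ with $V_s\subset U_s$. To turn a refinement into a shrinking, assign each of its elements to a set $U_s$ containing it and unite those assigned to the same $s$. This neither raises multiplicity nor lowers Lebesgue numbers.

\begin{Def}
The {\it $n$-th Lebesgue number} $L^n(\cU,A)$ is the supremum of the Lebesgue numbers, computed in the metric space $A$, of the refinements of $\cU|_A=\{U_s\cap A\}_{s\in S}$ that have multiplicity at most $n+1$.
\end{Def}

Restricting refinements to $A$ gives $L^n(\cU,A)\ge L^n(\cU,X)$.

\begin{Def}
Each of the following dimensions is the least $n$ with the stated property, or $\infty$ if there is no such $n$.
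\begin{itemize}
\item[1.] $\asdim(X)$ (respectively, $\ad(X)$): $L^n(\cU,X)\to\infty$ as $L(\cU,X)\to\infty$, where $\cU$ ranges over all covers (respectively, all finite covers) of $X$.
\item[2.] $\DC(X)$ (respectively, $\dc(X)$): every coarse family (respectively, every finite coarse family) has a coarse refinement of multiplicity at most $n+1$.
\item[3.] $\dls(X)$: for every finite coarse family $\cU$, $L^n(\cU,A)\to\infty$ as $A\to\infty$.
\end{itemize}
\end{Def}

\section{Multiplicity and colorings}

\begin{Def}
An {\it $r$-chain} is a finite sequence of points in which consecutive terms are at distance at most $r$. An {\it $(n,r,D)$-coloring} of $A\subset X$ is a function $A\to\{0,\dots,n\}$ for which all monochromatic $r$-chains in $A$ have diameter at most $D$.
\end{Def}

\begin{Lem}\label{Color}
If $L^n(\cU,A)>(n+1)r$, then $A$ can be colored with $0,\dots,n$ so that every monochromatic $r$-chain lies in an element of $\cU$.
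\end{Lem}
\begin{proof}
Work in the space $A$. Let $\cV$ be a refinement of $\cU|_A$ of multiplicity at most $n+1$ and Lebesgue number greater than $(n+1)r$. Let $T_j(x)$ be the set of elements of $\cV$ that contain $B(x,jr)$. The sets $T_0(x)\supset\dots\supset T_{n+1}(x)$ are nonempty and have at most $n+1$ elements. Hence $T_j(x)=T_{j+1}(x)$ for some $j\le n$. Color $x$ with such a $j$.

If $x$ and $y$ have color $j$ and $d(x,y)\le r$, then $T_j(x)=T_{j+1}(x)\subset T_j(y)$, and symmetrically. So $T_j$ is constant along an $r$-chain of color $j$, and any of its elements contains the chain.
\end{proof}

\begin{Cor}[Gromov]\label{Gromov}
$\asdim(X)\le n$ if and only if for every $r>0$ there is $D$ such that $X$ has an $(n,r,D)$-coloring.
\end{Cor}
\begin{proof}
If $\asdim(X)\le n$, apply \ref{Color} to the cover by all balls of one sufficiently large radius.

Conversely, given $M>0$, take an $(n,2M,D)$-coloring. Call two points equivalent if a monochromatic $2M$-chain joins them. The sets $B(C,M)$, with $C$ an equivalence class, form a cover of Lebesgue number at least $M$. Those of one color are disjoint, so the multiplicity is at most $n+1$. This cover refines every cover of Lebesgue number greater than $D+2M$.
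\end{proof}

\begin{Lem}\label{Finite}
If $\asdim(X)>n$, then there is $r>0$ such that, for every $D>0$ and every bounded $K\subset X$, some finite subset of $X\setminus K$ has no $(n,r,D)$-coloring.
\end{Lem}
\begin{proof}
By \ref{Gromov}, choose $r$ so that $X$ has no $(n,r,D')$-coloring for any $D'$. Suppose every finite $F\subset X\setminus K$ has an $(n,r,D)$-coloring. The functions that restrict to such a coloring of $F$ form a closed subset of the compact space $\{0,\dots,n\}^X$, and these subsets have the finite intersection property. So some function on $X$ restricts to an $(n,r,D)$-coloring of $X\setminus K$. Each of its monochromatic $r$-chains either misses $K$ and has diameter at most $D$, or lies in the bounded set $B(K,D+r)$. This contradicts the choice of $r$.
\end{proof}

\begin{Rem}\label{ColorCredit}
We claim no novelty for this section. Lemma \ref{Color} is a discrete form of the Kolmogorov--Ostrand passage from multiplicity to colors (see \cite{Os} and 3.3 in \cite{BD}), and \ref{Gromov} is from \cite{Gr}. The compactness argument is that of de Bruijn and Erd\H{o}s \cite{BE}. It is applied to asymptotic dimension in \cite{B+}.
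\end{Rem}

\section{Pasting of coarse families}

\begin{Lem}\label{Paste}
Let $E_0,E_1,\dots$ be bounded sets with $\dist(E_j,E_k)\ge k$ for $j<k$. Suppose $\cU=\{U_s\}_{s\in S}$ is a coarse family and $\cW^k=\{W^k_s\}_{s\in S}$ are shrinkings of $\cU$ with $L(\cW^k,E_k)\to\infty$. Then $\cU$ has a coarse shrinking $\cV$ such that $\cV|_{E_k}=\cW^k|_{E_k}$ for all $k$.
\end{Lem}
\begin{proof}
Put
$$V_s=U_s\setminus\bigcup_k\,(E_k\setminus W^k_s).$$
The sets $E_k$ are disjoint, so $\cV$ has the required restrictions. Given $M$, choose $N>M$ with $L(\cW^k,E_k)>M$ for all $k>N$. A set $P$ of diameter at most $M$ that is far enough from $x_0$ lies in some $U_s$ and misses $E_0,\dots,E_N$. It therefore meets at most one $E_k$. If it meets none, then $P\subset V_s$. If it meets $E_k$, then $P\subset W^k_t$ for some $t$, and so $P\subset V_t$.
\end{proof}

\begin{Prop}\label{Local}
For every index set $S$ the following conditions are equivalent:
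\begin{itemize}
\item[1.] Every coarse family indexed by $S$ has a coarse refinement of multiplicity at most $n+1$.
\item[2.] For every coarse family $\cU$ indexed by $S$, $L^n(\cU,A)\to\infty$ as $A\to\infty$.
\end{itemize}
\end{Prop}
\begin{proof}
1$\implies$2. If $\cV$ is such a refinement of $\cU$, then $L^n(\cU,A)\ge L(\cV,A)$.

2$\implies$1. Let $\cU$ be a coarse family indexed by $S$. For $k\ge0$ put
$$A_k=\{x\in X\mid k^2\le d(x,x_0)<(k+1)^2\},\qquad N_k=B(A_k,k).$$
Since $N_k\to\infty$, there are shrinkings $\cW^k$ of $\cU|_{N_k}$ of multiplicity at most $n+1$ whose Lebesgue numbers $t_k$ in $N_k$ tend to infinity. As families in $X$ they satisfy $L(\cW^k,A_k)\ge\min(t_k,k)$. Applying \ref{Paste} to $A_0,A_2,A_4,\dots$ gives a coarse shrinking $\cV$ of $\cU$ of multiplicity at most $n+1$ on the even annuli.

Now $\cV$ is again a coarse family indexed by $S$. The same step, applied to $\cV$ and $A_1,A_3,A_5,\dots$, gives a coarse shrinking of $\cV$ of multiplicity at most $n+1$ on the odd annuli. Being a shrinking of $\cV$, it keeps that bound on the even ones.
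\end{proof}

\begin{Cor}\label{Upper}
$\dc(X)=\dls(X)$ and $\DC(X)\le\asdim(X)$.
\end{Cor}
\begin{proof}
The equality is \ref{Local} for finite $S$. Suppose $\asdim(X)\le n$ and $\cU$ is coarse. For bounded $A$ put $\cU^A=\{U_s\cup(X\setminus A)\}_{s\in S}$. A ball of radius less than $L(\cU,A)/2$ either misses $A$ or lies in some $U_s$. Hence $L(\cU^A,X)\to\infty$ as $A\to\infty$, and so
$$L^n(\cU,A)=L^n(\cU^A,A)\ge L^n(\cU^A,X)\to\infty.$$
Apply \ref{Local}.
\end{proof}

\section{Comparison of the dimensions}

\begin{Thm}\label{Main}
If $X$ is an unbounded metric space, then
$$\asdim(X)=\ad(X)=\DC(X)\ \ge\ \dc(X)=\dls(X).$$
If $\asdim(X)$ is finite, then all five dimensions are equal.
\end{Thm}
\begin{proof}
By definition, $\ad(X)\le\asdim(X)$ and $\dc(X)\le\DC(X)$. In view of \ref{Upper}, it suffices to assume $\asdim(X)>n$ and to prove:
\begin{itemize}
\item[a.] $\ad(X)>n$;
\item[b.] $\DC(X)>n$;
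\item[c.] $\dc(X)>n$, provided $m=\asdim(X)$ is finite.
\end{itemize}
Take $r$ from \ref{Finite}. Call a family {\it $D$-thin} if every $r$-chain contained in one of its elements has diameter at most $D$. By \ref{Color}, if $E$ has no $(n,r,D)$-coloring and $\cV|_E$ is $D$-thin, then
\begin{equation}\label{Bound}
L^n(\cV,E)\le(n+1)r.
\end{equation}

a. Given $k\ge1$, take a finite set $E$ with no $(n,r,4k)$-coloring. The set $X\setminus E$ and the balls $B(x,2k)$, $x\in E$, form a finite cover $\cV$ with $L(\cV,X)\ge k$. By \eqref{Bound}, $L^n(\cV,X)\le L^n(\cV,E)\le(n+1)r$, a bound independent of $k$.

b and c. We first choose covers $\cW^k$ of $X$, $k\ge0$, all indexed by one set $S$, such that $L(\cW^k,X)\ge k$ and $\cW^k$ is $D_k$-thin for some $D_k>0$. For b, let $S=X$ and $W^k_x=B(x,k)$. For c, let $S=\{0,\dots,m\}$, take an $(m,2k+r,D)$-coloring of $X$ from \ref{Gromov}, with color classes $C_s$, and let $W^k_s=B(C_s,k)$. Moving each point of an $r$-chain in $W^k_s$ by at most $k$ produces a $(2k+r)$-chain in $C_s$, so $D_k=D+2k$ works.

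Using \ref{Finite}, choose successively finite sets $E_k$ that have no $(n,r,D_k)$-coloring and miss $B(\{x_0\}\cup E_0\cup\dots\cup E_{k-1},k)$. Lemma \ref{Paste}, with $U_s=X$ for all $s$, gives a coarse family $\cV$ indexed by $S$ with $\cV|_{E_k}=\cW^k|_{E_k}$. Now $E_k\to\infty$, while $L^n(\cV,E_k)\le(n+1)r$ by \eqref{Bound}. So the conditions of \ref{Local} fail for $S$. This proves b, and also c, where $S$ is finite.
\end{proof}

\begin{Rem}
Theorem \ref{Main} contains statements (1) and (2) of the introduction. Indeed, if one of $\asdim(X)$, $\ad(X)$, $\DC(X)$ is finite, then $\asdim(X)$ is finite and all five dimensions agree. In \cite{BD} the first two equalities of \ref{Main} are obtained only when $\asdim(X)<\infty$.
\end{Rem}

\section{Coarse dimension and expanders}

In this section we show that the finiteness hypothesis in \ref{Main} is needed. We use two facts about a uniformly random $3$-regular graph on $N$ vertices. In each of them the stated property holds with probability tending to $1$ as the even number $N$ tends to infinity.
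\begin{itemize}
\item[1.] (Bollob\'as \cite{Bo}.) There is a constant $\gamma>0$ such that at least $\gamma|P|$ edges leave every set $P$ of at most $N/2$ vertices.
\item[2.] (See \cite{HLW}, Theorem 4.16.) For every $\delta>0$ there is a constant $\epsilon>0$ such that at least $(1-\delta)|P|$ edges leave every set $P$ of at most $\epsilon N$ vertices.
\end{itemize}
Choose $3$-regular graphs $G_k$ with $|G_k|\to\infty$ so that $G_k$ satisfies 1, and satisfies 2 for $\delta=1,\frac12,\dots,\frac1k$. They are connected and have the following properties.
\begin{itemize}
\item[(E)] For every $\eta>0$ there is $\rho>0$ such that, for all $k$, any two sets of at least $\eta|G_k|$ vertices of $G_k$ are at distance at most $\rho$.
\item[(S)] For every $\delta>0$ there is $\epsilon>0$ such that, for large $k$, all subgraphs of $G_k$ with at most $\epsilon|G_k|$ vertices have average degree at most $2+\delta$.
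\end{itemize}
Property (E) holds because passing to the $1$-neighborhood multiplies the size of a set by at least $1+\gamma/3$, until that size exceeds $|G_k|/2$. Property (S) follows from 2 by counting edges. We will also use that, for degrees at most $3$, a ball of radius $R$ has fewer than $3^{R+1}$ vertices.

\begin{Lem}\label{Sparse}
For every integer $M\ge1$ there are $\delta,D>0$ with the following property. Let $H$ be a finite graph with degrees at most $3$, all of whose subgraphs have average degree at most $2+\delta$. Then the vertex set of $H$ has a cover of multiplicity at most $2$, by sets of diameter at most $D$, such that every $M$-ball lies in an element of the cover.
\end{Lem}
\begin{proof}
Put $\ell=6M$, $D=5\ell$ and $\delta=3^{-3\ell-1}$. Given $h:H\to\mathbb Z/\ell$, call a path {\it ascending} if $h$ increases by $1$ at each step. We construct $h$ that changes by at most $1$ along each edge and satisfies the following condition. For every residue $a$, each component $K$ of $H\setminus h^{-1}(a)$ contains a connected set of at most $3\ell$ vertices from which all other vertices of $K$ can be reached by ascending paths in $K$.

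This suffices. An ascending path that avoids $a$ has fewer than $\ell$ edges, so $\diam K\le D$. An $M$-ball is connected and $h$ cannot take both values $0$ and $3M$ on it. Thus the components for $a=0$ and $a=3M$ form the required cover.

We use induction on $|H|$ and may assume $H$ is connected. If $|H|\le3\ell$, let $h$ be constant. If $H$ has a vertex $v$ with only one neighbor $u$, extend $h$ from $H\setminus\{v\}$ by $h(v)=h(u)+1$. For each $a$, the vertex $v$ is then removed, or is a component by itself, or joins the component of $u$ by an ascending step.

In the remaining case all degrees are $2$ or $3$, and at most $\delta|H|$ vertices have degree $3$. Some vertex is then farther than $3\ell$ from all vertices of degree $3$. As $H$ is connected and $|H|>3\ell$, there is a path $v_0,v_1,\dots,v_{3\ell+1}$, possibly with $v_0=v_{3\ell+1}$, whose $3\ell$ inner vertices have degree $2$. Delete the inner vertices and apply the inductive hypothesis. Extend $h$ so that it ascends for $\ell$ steps from each end of the path, and interpolate over the middle $\ell$ vertices. Each residue $a$ occurs on both ascending parts. So the removal of $h^{-1}(a)$ cuts the inner vertices into segments, each of which is either a whole component or is attached to a single old component as an ascending path. The condition is preserved.
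\end{proof}

\begin{Thm}\label{Example}
Let $X$ be the disjoint union of the vertex sets of the graphs $G_k$, with a metric that extends their path metrics and satisfies $\dist(G_j,G_k)\ge k$ for $j<k$. Then $\asdim(X)=\infty$ and $\dc(X)=1$.
\end{Thm}
\begin{proof}
Suppose $\asdim(X)\le n$. Take $\rho$ from (E) for $\eta=1/(3n+3)$, and take an $(n,\rho,D)$-coloring of $X$. Some color occupies at least $3\eta|G_k|$ vertices of $G_k$. Divide these vertices into classes connected by $\rho$-chains. Each class has fewer than $3^{D+1}$ vertices, which is less than $\eta|G_k|$ for large $k$. So the classes can be split into two groups with at least $\eta|G_k|$ vertices each. The two groups are at distance greater than $\rho$, contrary to (E).

By \ref{Upper} it remains to prove $\dls(X)=1$. Choose $y_k,z_k\in G_k$ with $d(y_k,z_k)\to\infty$. The complements of $\{y_k\}_{k\ge1}$ and $\{z_k\}_{k\ge1}$ form a coarse family $\cU$. Since $G_k$ is connected and lies in neither element, $L^0(\cU,G_k)\le1$ by \ref{Color}. Thus $\dls(X)\ge1$.

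Now let $\cU$ be any coarse family with $q<\infty$ elements, and let $M\ge1$ be an integer. Take $\delta$ and $D$ from \ref{Sparse}, then $\epsilon$ from (S), and then $\rho$ from (E) for $\eta=\min(1/q,\,3^{-D-2M-1}\epsilon)$. Let $k$ be so large that (S) applies and $L(\cU,G_k)>\max(\rho,D)$, and work in $G_k$. Some $U_s$ contains the $\rho$-balls about at least $|G_k|/q$ vertices. By (E), the set $Z=G_k\setminus U_s$ has fewer than $\eta|G_k|$ vertices. So the subgraph $H$ induced on $B(Z,D+2M)$ has at most $\epsilon|G_k|$ vertices, and \ref{Sparse} gives a cover $\cW$ of $H$.

Keep the elements of $\cW$ that meet $Z$. They lie in $B(Z,D)$, and each lies in an element of $\cU$. Unite all other elements of $\cW$ with $G_k\setminus B(Z,D)$ into one set $W\subset U_s$. The result refines $\cU$ and has multiplicity at most $2$. An $M$-ball of $G_k$ that misses $B(Z,D)$ lies in $W$. One that meets $B(Z,D)$ is contained in $H$, hence is an $M$-ball of $H$ and lies in an element of $\cW$. So the refinement has Lebesgue number at least $M$ in $G_k$.

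Taken together for all large $k$, these refinements show that $L^1(\cU,A)\ge M$ for all bounded $A$ far enough from $x_0$. Thus $\dls(X)\le1$.
\end{proof}

\begin{Rem}
Theorems \ref{Main} and \ref{Example} answer Problems 10.1 and 10.2 of \cite{BD}. The space in \ref{Example} is proper, and the coarse dimension of a proper space equals the covering dimension of its Higson corona (\cite{BD}, Corollary 8.2). So the dimension of the corona can differ from the asymptotic dimension. This answers Problem 1 of \cite{Dr}, which is described as open in \cite{DM} and \cite{Si}. We know of no earlier solution.

It is well known that expanders have infinite asymptotic dimension. The removal of leaves and long paths in \ref{Sparse} is a standard device of graph theory, called path degeneracy (see \cite{LO}).
\end{Rem}

\section{Open problems}

By \ref{Main}, the questions in Section 10 of \cite{BD} about $\ad$ and $\DC$ are questions about $\asdim$. In particular, for unbounded spaces the product inequality for $\asdim$ holds for these two dimensions as well. We do not settle the following parts of those questions.

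\begin{Problem}
Can a finitely generated group, or a space of slow dimension growth in the sense of \cite{Dr}, have finite coarse dimension and infinite asymptotic dimension?
\end{Problem}

\begin{Problem}
Does $\dc(X\times Y)\le\dc(X)+\dc(Y)$ hold for all unbounded $X$ and $Y$? What is $\dc(X\times X)$ for the space in \ref{Example}?
\end{Problem}

\end{document}
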